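\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\eD}{\mathcal D}
\newcommand{\eF}{\mathcal F}
\newcommand{\eN}{\mathcal N}
\newcommand{\eB}{\mathcal B}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\be}{\boldsymbol e}
\newcommand{\sa}{\mathsf a}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The regularity threshold in Arnold's problem]{The regularity threshold in Arnold's problem on the number of periodic points}
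\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity is needed for almost every diffeomorphism, in the sense of prevalence, to have at most exponentially many periodic points. If the derivative has modulus of continuity $|\log t|^{-\alpha}$ for some $\alpha>0$, then an exponential bound is prevalent. If the modulus decays more slowly than all these powers and the dimension is at least three, then it is not. In the second case we give a superexponential lower bound in terms of the modulus.
\end{abstract}

\maketitle
\tableofcontents

\section{Overview}

Arnold asked for a proof that the number of points of period $n$ of a typical map grows at most exponentially in $n$; see \cite[Problems 1992-13, 1994-47]{Ar}. Kaloshin \cite[\S4, Problem 1]{Ka} posed the version in which ``typical'' means prevalent. The purpose of this paper is to locate the point, in the scale of spaces between $C^1$ and $C^2$, at which the answer to this question changes. It lies far below the H\"older classes, and even below the Dini condition.

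\subsection{The setup}
Let $B\subset\bR^d$ be a closed ball. By a \emph{modulus} we mean a continuous, concave, strictly increasing function $\om:[0,\infty)\to[0,\infty)$ with $\om(0)=0$ and $\om(1)=1$. Concavity gives
\begin{equation}\label{eq: conc}
\om(\lambda t)\le\lambda\om(t),\quad\lambda\ge1 .
\end{equation}
We write $C^{1,\om}$ for the Banach space of $C^1$ maps $f:B\to\bR^d$ with finite norm
\[
\|f\|_\om=\|f\|_{C^1}+[Df]_\om,\qquad [Df]_\om=\sup_{x\ne y}\frac{\|Df(x)-Df(y)\|}{\om(|x-y|)} .
\]
By (\ref{eq: conc}), the radius of $B$ is immaterial, and
\begin{equation}\label{eq: bump}
\|D\phi\|_\infty\le\kappa,\quad \|D^2\phi\|_\infty\le\kappa/r\quad\Longrightarrow\quad[D\phi]_\om\le2\kappa/\om(r).
\end{equation}
Following \cite{KH}, we consider the open set $\eD_\om\subset C^{1,\om}$ of diffeomorphisms of $B$ onto a subset of its interior. For $f\in\eD_\om$ put
\[
P_n(f)=\#\{x\in B:\ f^n(x)=x\},\qquad \boldsymbol p(f)=\limsup_{n\to\infty}\frac1n\log P_n(f).
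\]
We count all fixed points of $f^n$, isolated or not. The sets $\{P_n\ge N\}$ are $F_\sigma$ in the $C^0$ topology, so these functions are Borel. We call $f$ an \emph{Artin--Mazur} diffeomorphism if $\boldsymbol p(f)<\infty$.

A Borel set $\mathcal S\subset C^{1,\om}$ is \emph{shy} if there is a compactly supported probability measure on $C^{1,\om}$ that vanishes on every translate of $\mathcal S$; see \cite{HSY}. A property is \emph{prevalent} in $\eD_\om$ if the elements of $\eD_\om$ that lack it form a shy set.

\subsection{Statements of the main results}
Our first theorem says that any power of the logarithm suffices.

\begin{theorem}\label{th: up}
Let $d\ge1$, and suppose that $\om(t)=O(|\log t|^{-\alpha})$ as $t\to0$, for some $\alpha>0$. Then the Artin--Mazur property is prevalent in $\eD_\om$.
\end{theorem}

The reason for this condition is found in the quantity
\[
J_\om(n)=\max\{j\in\bZ:\ \om(2^{-j})\ge2^{-n}\}.
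\]
This is the number of dyadic scales at which a derivative with modulus $\om$ can still oscillate by $2^{-n}$. The hypothesis of Theorem \ref{th: up} says that $J_\om$ grows at most exponentially. The next theorem turns scales into periodic points.

\begin{theorem}\label{th: low}
For every $d\ge3$ there are constants $\alpha_0,\Lambda>0$ with the following property. Suppose that $\liminf_{t\to0}\om(t)|\log t|^{\alpha_0}>0$. Then there exist $\ve_0>0$ and a random map $f_*\in\eD_\om$ such that, for every $h$ with $\|h\|_\om\le\ve_0$, the map $f=f_*+h$ belongs to $\eD_\om$, is $\Lambda$-Lipschitz, and almost surely satisfies
\begin{equation}\label{eq: low}
P_{2n}(f)\ge J_\om(n)^{\frac1{4d+11}}\quad\text{for infinitely many }n .
\end{equation}
Consequently, the $\Lambda$-Lipschitz maps in $\eD_\om$ that satisfy (\ref{eq: low}) do not form a shy set.
\end{theorem}

The two theorems together decide the question for every modulus for which the limit
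\[
\alpha(\om)=\lim_{t\to0}\frac{\log(1/\om(t))}{\log\log(1/t)}\in[0,\infty]
\]
exists. This includes all the usual moduli built from powers, logarithms and exponentials.

\begin{corollary}[The threshold]\label{cor: thr}
Let $d\ge3$ and suppose that $\alpha(\om)$ exists. The Artin--Mazur property is prevalent in $\eD_\om$ if and only if $\alpha(\om)>0$.
\end{corollary}

For instance, when $\om(t)\asymp1/\log\log(1/t)$, the growth in (\ref{eq: low}) is doubly exponential. As the threshold is approached from the other side, the exponential rate blows up.

\begin{corollary}\label{cor: rate}
Let $d\ge3$ and $0<\alpha(\om)<\alpha_0$. The set of $f\in\eD_\om$ such that
\[
h_{\rm top}(f)\le d\log\Lambda,\qquad\frac{\log2}{(8d+22)\,\alpha(\om)}\le\boldsymbol p(f)<\infty
\]
is not shy.
\end{corollary}

\begin{remark}
The law of $f_*$ is a Borel measure for the $C^1$ topology, but it is not compactly supported in $C^{1,\om}$. We therefore do not claim that (\ref{eq: low}) is prevalent in an open set. We also leave open the lower bound in dimensions $d\le2$, and the case of moduli that oscillate between the two regimes.
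\end{remark}

\subsection{Related results}
Artin and Mazur \cite{AM} proved an exponential bound on the number of isolated periodic points for a dense set of maps. Such a bound is not Baire generic. Arbitrarily fast growth is locally generic by the work of Kaloshin \cite{Ka}, Bonatti, D\'iaz and Fisher \cite{BDF}, Berger \cite{Be}, and Asaoka, Shinohara and Turaev \cite{AST}. Berger \cite{Be} also showed that fast growth can occur at every parameter of a locally generic finite-parameter family of finite smoothness. Families of class $C^\infty$ are treated in \cite{Typ}. These results concern Baire category, in spaces of maps or of families, and do not decide prevalence.

The closest earlier result is due to Kaloshin and Hunt \cite{KH0,KH}. For $\rho,\delta>0$, a prevalent $C^{1+\rho}$ diffeomorphism satisfies $P_n\le\exp(Cn^{1+\delta})$. They estimate the hyperbolicity of the periodic points, deduce that these points are separated, and count them by packing. Theorem \ref{th: up} gives an exponential bound under a much weaker hypothesis. Packing cannot be used here: for a logarithmic modulus, even exponential hyperbolicity separates periodic points only by doubly exponentially small distances.

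Several ingredients of our proofs are known. Perturbing a trajectory at its last point, and sorting trajectories by their close returns, are ideas of \cite{KH}. We count zeros by the Kac--Rice method \cite{AW}. That subharmonic orbits require multipliers near roots of unity goes back to \cite{SS,CMY}. The model in Theorem \ref{th: low} is a blender of Bonatti and D\'iaz \cite{BD}. We balance contraction against expansion along its orbits as in \cite{ABCDW}, and we adjust multipliers in the spirit of Franks \cite{Fr}. Lemma \ref{lemma: flat} is a simple form of the quantitative differentiation theorem of Dorronsoro \cite{Do}.

\subsection{Organization of the paper}
Theorem \ref{th: up} rests on a bound for the probability that a given point returns $\ve$-close to itself. The bound is the optimal $\ve^d$, up to an exponential factor and a fixed power of $\om(\ve)$. It is proved in Subsections \ref{s: ret} and \ref{s: KR} and applied in Subsection \ref{s: up}.

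For Theorem \ref{th: low} we arrange that the multiplier of a periodic orbit, observed at finer and finer scales, performs a random walk around $-1$. Each passage through $-1$ produces a point of twice the period. This is done in Subsection \ref{s: low}, and the corollaries are deduced in Subsection \ref{s: cor}. Appendix \ref{s: mat} contains the linear algebra we need. Appendix \ref{s: slopes} contains two lemmas on the slopes of Lipschitz functions.

\section{Proofs}

\subsection{Close returns}\label{s: ret}
This subsection is deterministic. Let $g\in\eD_\om$ and $\Lambda\ge2$ satisfy
\begin{equation}\label{eq: bilip}
\Lambda^{-1}|x-y|\le|g(x)-g(y)|\le\Lambda|x-y|,\qquad[Dg]_\om\le\Lambda .
\end{equation}
The letter $C$ denotes large constants depending on $d$ and $\Lambda$, and $\smin$ denotes the least singular value of a complex matrix. For $x\in B$ we set
\[
x_t=g^t(x),\qquad\delta_t=|x_t-x|,\qquad\mu_0=1,\qquad\mu_k=\min(1,\delta_1,\dots,\delta_k).
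\]
For an integer $N$ we write $N'=\lfloor N/2\rfloor$.

\begin{lemma}\label{lemma: arith}
\emph{(i)} $\delta_{\gcd(a,b)}\le(2\Lambda)^{a+b}\max(\delta_a,\delta_b)$.

\emph{(ii)} If $1\le k\le N$ and $\delta_k\le\mu_{k-1}$, then $\mu_{k-1}\ge(2\Lambda)^{-N}\mu_{N'}$.

\emph{(iii)} If $qe\le N$, $\delta_e\le r$ and $|y-x|\le r$, then $\|Dg^{qe}(y)-(Dg^e(x))^q\|\le C^N\om(r)$.
\end{lemma}

\begin{proof}
For $a>b$ we have $\delta_{a-b}\le\Lambda^b|x_a-x_b|\le(2\Lambda)^b\max(\delta_a,\delta_b)$. The step $(a,b)\mapsto(a-b,b)$ of the Euclidean algorithm lowers $a+b$ by $b$, so (i) follows.

In (ii) we may assume that $\mu_{k-1}=\delta_l$ with $l<k$. Then $\delta_{k-l}\le(2\Lambda)^N\delta_l$, and one of $l$, $k-l$ is at most $N'$.

For (iii), note that $|g^t(y)-x_{t\bmod e}|\le(N+1)\Lambda^Nr$ for $t\le N$. Now compare the two products factor by factor, using (\ref{eq: conc}).
\end{proof}

\begin{lemma}\label{lemma: res}
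Suppose that $e\mid a\mid b$, $a<b\le N$, $\delta_a>0$, and
\[
\om(\delta_e)\le\gamma,\qquad\om(\delta_a)\le\gamma,\qquad\delta_b\le\gamma\delta_a .
\]
Then there is $\zeta\in\mathbb C$ with $\zeta^{b/e}=1\ne\zeta^{a/e}$ and $\smin(Dg^e(x)-\zeta)\le C^N\gamma$.
\end{lemma}

\begin{proof}
Let $A=Dg^e(x)$, $v=x_a-x$ and $Q(z)=(z^{b/e}-1)/(z^{a/e}-1)$. By Lemma \ref{lemma: arith}(iii),
\[
x_b-x=\sum_{0\le q<b/a}\bigl(g^{qa}(x+v)-g^{qa}(x)\bigr)=Q(A)v+O(C^N\gamma|v|).
\]
Hence $\smin(Q(A))\le C^N\gamma$. The poles of $1/Q$ are simple, and its residues have modulus at most $2e/b$. The partial fraction expansion of $1/Q$ thus gives $\min_{Q(\zeta)=0}\smin(A-\zeta)\le2\smin(Q(A))$.
\end{proof}

Let $\eN(n)=\{n,n',n'',\dots,1\}$. We say that $N\in\eN(n)$ is an \emph{$s$-drop} if
\[
\mu_{N'}>0,\qquad\om(\mu_{N'})\le2^{-s},\qquad\mu_N\le2^{-s}\mu_{N'} .
\]
Each large drop uses up an eigenvalue, so there can be only a few.

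\begin{lemma}\label{lemma: drop}
There is $K_0=K_0(d,\Lambda)\ge1$ with the following properties.

\emph{(i)} For every $s>0$ there are at most $d$ $s$-drops $N\in\eN(n)$ with $N\le s/K_0$.

\emph{(ii)} Suppose that $s_N\in[0,U]$ for $N\in\eN(n)$, and that $N$ is an $s_N$-drop whenever $s_N>0$. Then $\sum_Ns_N\le4K_0n+4dU$.
\end{lemma}

\begin{proof}
Suppose that $N_1<\dots<N_{d+1}=N\le s/K_0$ are $s$-drops. For $i\le d+1$ write $\mu_{N_i'}=\delta_{l_i}$ with $l_i\le N_i'$, and write $\mu_N=\delta_{l_{d+2}}$ with $l_{d+2}\le N$. Since $N_{i+1}'\ge N_i$, we have $\delta_{l_{i+1}}\le2^{-s}\delta_{l_i}$.

Put $e_i=\gcd(l_i,\dots,l_{d+2})$. Lemma \ref{lemma: arith}(i) gives $\delta_{e_i}\le C^N\delta_{l_i}$. Moreover $\delta_{e_i}\ge\delta_{l_i}>0$ for $i\le d+1$, because $e_i\le N_i'$. With $\gamma=C^N2^{-s}$, which is less than $1$ when $K_0$ is large, we obtain
\[
\om(\delta_{e_i})\le\gamma,\qquad\delta_{e_{i+1}}\le\gamma\delta_{e_i},\qquad1\le i\le d+1 .
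\]
In particular $e_i$ is a proper divisor of $e_{i+1}$. Apply Lemma \ref{lemma: res} to the triples $(e_1,e_i,e_{i+1})$. It yields numbers $\zeta_1,\dots,\zeta_{d+1}$ at which the characteristic polynomial $\Pi$ of $Dg^{e_1}(x)$ has modulus at most $C^N2^{-s}$.

For $i<j$ we have $\zeta_i^{e_j/e_1}=1\ne\zeta_j^{e_j/e_1}$. So the $\zeta_i$ are distinct roots of unity of order dividing $e_{d+2}/e_1$, and they are $1/N$ apart. Since $\Pi$ is monic of degree $d$, Lagrange interpolation gives
\[
1=\Bigl|\sum_i\frac{\Pi(\zeta_i)}{\prod_{j\ne i}(\zeta_i-\zeta_j)}\Bigr|\le C^N2^{-K_0N}.
\]
This is false for large $K_0$, which proves (i).

In (ii), the terms with $s_N<2K_0N$ add up to at most $4K_0n$. By (i), each interval $[2^p,2^{p+1})$ with $1\le2^p\le U$ contains at most $d$ of the other terms.
\end{proof}

\subsection{A Kac--Rice type estimate}\label{s: KR}
Here and in the next subsection we assume the hypothesis of Theorem \ref{th: up}, in the form
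\begin{equation}\label{eq: logH}
\log(2/t)\le C\om(t)^{-1/\alpha},\qquad0<t\le1 .
\end{equation}
Fix a smooth function $\chi$ that equals $1$ on $[-2,2]^d$ and is supported in $[-3,3]^d$. Set $\eta_j=j^{-2}\om(2^{-j})$ and
\[
\xi(x)=\sum_{j\ge1}\eta_j\sum_{z\in2^{-j}\bZ^d}\chi\bigl(2^j(x-z)\bigr)\bigl(2^{-j}a_{j,z}+b_{j,z}(x-z)\bigr).
\]
The entries of the vectors $a_{j,z}$ and of the matrices $b_{j,z}$ are independent and uniform in $[-1,1]$. By (\ref{eq: bump}) the $j$-th term has norm $O(j^{-2})$. Hence $\xi$ depends continuously on the coefficients in the product topology, and its law is compactly supported in $C^{1,\om}$.

Fix $f\in C^{1,\om}$ and put $g=f+\xi$. We have to show that $\boldsymbol p(g)<\infty$ almost surely on the event $\{g\in\eD_\om\}$. This event is open. It is therefore a countable union of compact boxes, each obtained by restricting finitely many coefficients to nondegenerate closed intervals.

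We condition on one such box. The coefficients remain independent, their densities are uniformly bounded, and by compactness (\ref{eq: bilip}) holds with a fixed $\Lambda$. Constants may now depend on $\om$, $B$, $f$ and the box.

Fix $x\in B$. Let $\eF_k$ be the $\sigma$-algebra generated by $x_1,\dots,x_k$ and $Dg(x_0),\dots,Dg(x_{k-1})$.

\begin{lemma}\label{lemma: fresh}
On the event $\{\mu_{k-1}\ge\tau\}$, where $\tau>0$, we have
\[
\bP(\delta_k\le\ve\mid\eF_{k-1})\le C^k\om(\tau)^{-C}(\ve/\tau)^d .
\]
If we also require that $\smin(Dg^k(x)-\zeta)\le\gamma$, for a given $\zeta\in\mathbb C$, then the bound holds with an additional factor $\gamma$.
\end{lemma}

\begin{proof}
The points $x_0,\dots,x_{k-2}$ are at distance at least $\Lambda^{-k}\tau$ from $x_{k-1}$. Let $j$ be the least integer with $10\sqrt d\,2^{-j}\le\Lambda^{-k}\tau$. Then $2^{-j}\ge C^{-k}\tau$, and (\ref{eq: logH}) gives $\eta_j\ge C^{-k}\om(\tau)^C$. Let $z$ be the point of $2^{-j}\bZ^d$ nearest to $x_{k-1}$, with a fixed rule for ties.

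The bump with index $(j,z)$ vanishes near $x_0,\dots,x_{k-2}$. So changing $a=a_{j,z}$ and $b=b_{j,z}$ alters neither $z$ nor the variables that generate $\eF_{k-1}$. We may therefore fix $z$ and all the other coefficients. Then
\[
x_k=\text{const}+\eta_j\bigl(2^{-j}a+b(x_{k-1}-z)\bigr),\qquad Dg(x_{k-1})=\text{const}+\eta_jb .
\]
For each $b$, the probability over $a$ that $\delta_k\le\ve$ is at most $C(2^j\ve/\eta_j)^d$. This proves the first claim.

The additional condition implies $\smin(b+Z)\le t:=\Lambda^k\gamma/\eta_j$ for a fixed complex matrix $Z$. Some row of $b+Z$ is then within $\sqrt d\,t$ of the span of the others. A unit normal to this span has a coordinate of modulus at least $d^{-1/2}$. So one entry of that row, given all other entries, is confined to an interval of length $2dt$. The probability of this is at most $Ct$.
\end{proof}

Applying this lemma once for each $N\in\eN(n)$ would lose $\log n$ powers of $\om(\ve)$. Lemma \ref{lemma: drop} reduces the loss to a bounded power.

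\begin{proposition}\label{prop: ret}
For $x\in B$, $n\ge1$ and $0<\ve\le1$ we have $\bP(\mu_n\le\ve)\le C^n\om(\ve)^{-C}\ve^d$.
\end{proposition}

\begin{proof}
We may assume that $\ve=2^{-j}$. Put $u(i)=\log_2(1/\om(2^{-i}))$, $U=u(j)$, and
\[
j_N=\min\bigl(j,\lfloor\log_2(1/\mu_N)\rfloor\bigr),\qquad r_N=j_N-j_{N'} .
\]
Call $(r_N)_{N\in\eN(n)}$ the \emph{profile}. On our event $\sum r_N=j$. Fix a profile that occurs there for at least one map $g$.

If $r_N\ge1$, then $2^{-j_{N'}-1}<\mu_{N'}\le2^{-j_{N'}}$ and $\mu_N\le2^{-j_N}$. So $N$ is an $s_N$-drop with
\[
s_N=\min\bigl(r_N-1,\,u(j_{N'})\bigr).
\]
If $r_N=0$ we put $s_N=0$. Lemma \ref{lemma: drop} gives $\sum s_N\le C(n+U)$.

We first bound the probability of the profile. Suppose that $r_N\ge1$, and let $k\in(N',N]$ be the first time with $\delta_k\le2^{-j_N}$. Lemma \ref{lemma: arith}(ii) shows that $\mu_{k-1}\ge C^{-N}2^{-j_{N'}}$. By Lemma \ref{lemma: fresh}, summed over $k$, the conditional probability of this step given $\eF_{N'}$ is at most $C^{N+u(j_{N'})}2^{-dr_N}$. It is also at most $1$. In all cases it is therefore at most $C^{N+s_N}2^{-dr_N}$. Multiplying over $N$, the profile has probability at most $C^{n+U}\ve^d$.

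It remains to count the profiles. Call $N$ \emph{steep} if $r_N-1>u(j_{N'})$. If $N$ is not steep, then $\log(1+r_N)\le1+s_N$. If $N$ is steep, then (\ref{eq: logH}) gives
\[
\log(1+r_N)\le\log(1+j_N)\le C\bigl(1+u(j_N)\bigr).
\]
Here $u(j_N)\le s_M$ if $M$ is the next steep element after $N$, and $u(j_N)\le U$ if there is none. It follows that $\prod(1+r_N)\le C^{n+U}$. The sum of $\prod(1+r_N)^{-2}$ over all sequences of nonnegative integers indexed by $\eN(n)$ is at most $2^n$. So at most $C^{n+U}$ profiles occur, and the proposition follows.
\end{proof}

Split the event $\{\mu_{k-1}\ge\tau\}$ according to the dyadic size of $\mu_{k-1}$. The number of pieces is controlled by (\ref{eq: logH}). Applying Proposition \ref{prop: ret} and Lemma \ref{lemma: fresh} to each piece, we get
\begin{align}
\bP(\mu_{k-1}\ge\tau,\ \delta_k\le\ve)&\le C^k\om(\tau)^{-C}\ve^d,\label{eq: KR1}\\
\bP\bigl(\mu_{k-1}\ge\tau,\ \delta_k\le\ve,\ \smin(Dg^k(x)-\zeta)\le\gamma\bigr)&\le C^k\om(\tau)^{-C}\ve^d\gamma.\label{eq: KR2}
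\end{align}
The point is that the factor $\tau^{-d}$ has disappeared.

\subsection{Proof of Theorem \ref{th: up}}\label{s: up}
We first rule out periodic orbits with extremely close returns.

\begin{lemma}\label{lemma: shallow}
There is $K_1$ such that, almost surely, for all large $n$, every point of least period $p\le n$ satisfies $\om(\mu_{p-1})\ge2^{-K_1n}$.
\end{lemma}

\begin{proof}
Let $R$ be a large constant, on which the constants $C$ do not depend. Put $U_i=R^in$ for $1\le i\le2d+4$, and $v_N=\log_2(1/\om(\mu_N))$. By Lemma \ref{lemma: arith}(ii) and the Borel--Cantelli lemma, it suffices to bound by $2^{-n}$ the probability that some point $x$ of least period $p\le n$ has $v_{p'}\ge U_{2d+4}$.

Consider such a point. The intervals $[v_{N'},v_N]$, $N\in\eN(p')$, tile $[0,v_{p'}]$. By (\ref{eq: conc}), $N$ is an $s$-drop for $s=\min(v_{N'},v_N-v_{N'})$. Apply Lemma \ref{lemma: drop} to the tiles contained in $[K_0n,\infty)$. At most $d$ of them have length at least $K_0n$, and the others have total length at most $4(d+1)K_0n$.

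Call the former tiles \emph{long}, together with the tile containing $K_0n$ in its interior, if there is one. The long tiles have at most $2d+2$ endpoints, so some interval $(U_i,U_{i+1})$ contains none of them. For large $R$ this interval must meet a long tile, and so it lies inside that tile. Thus, for some $N\le p'$,
\[
v_{N'}\le U_i,\qquad v_N\ge U_{i+1}.
\]

Define $\ve$ and $\tau$ by $\om(\ve)=2^{-U_{i+1}}$ and $\om(\tau)=2^{-2U_i}$. Let $k\le N$ be the first time with $\delta_k\le\ve$. For large $R$, Lemma \ref{lemma: arith}(ii) and (\ref{eq: conc}) give $\mu_{k-1}\ge2\tau$ and $(2\Lambda)^n\ve\le\tau$.

Let $e=\gcd(k,p)$. Then $e<p$ and $0<\delta_e\le C^n\ve$. Lemma \ref{lemma: res}, applied to $(e,e,p)$, gives a $p$-th root of unity $\zeta_0$ with $\smin(Dg^e(x)-\zeta_0)\le C^n\om(\ve)$. Put $\zeta=\zeta_0^{k/e}$. Using Lemma \ref{lemma: arith}(iii), we see that every $y\in B$ with $|y-x|\le\ve$ satisfies
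\[
\mu_{k-1}(y)\ge\tau,\qquad\delta_k(y)\le C^n\ve,\qquad\smin(Dg^k(y)-\zeta)\le C^n\om(\ve).
\]
So these three conditions define a set of volume at least $\ve^d/C$. For fixed $i,k,\zeta$, the expected volume of this set is at most $C^n\om(\tau)^{-C}\ve^d\om(\ve)$, by (\ref{eq: KR2}). Markov's inequality and a union bound over $i,k,p,\zeta$ show that the probability in question is at most $C^n\sum_i2^{(2C-R)U_i}$. This is at most $2^{-n}$ for large $R$.
\end{proof}

Now define $\tau$ by $\om(2\tau)=2^{-K_1n}$. For $p\le n$ let $Z_{p,n}$ be the number of points with $\delta_p=0$ and $\mu_{p-1}\ge2\tau$. For small $\ve$, the ball of radius $(2\Lambda)^{-n}\ve$ about such a point lies in $\{\mu_{p-1}\ge\tau,\ \delta_p\le\ve\}$. Any finitely many of these balls are eventually disjoint. Hence
\[
Z_{p,n}\le C^n\liminf_{\ve\to0}\ve^{-d}\vol\{\mu_{p-1}\ge\tau,\ \delta_p\le\ve\}.
\]
Fatou's lemma and (\ref{eq: KR1}) give $\bE\sum_{p\le n}Z_{p,n}\le C^n$. Almost surely, then, $\sum_{p\le n}Z_{p,n}\le(2C)^n$ for all large $n$. By Lemma \ref{lemma: shallow}, the same bound holds for $P_n(g)$. \qed

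\subsection{Proof of Theorem \ref{th: low}}\label{s: low}
We write $x=(u,c,s)\in\bR\times\bR\times\bR^{d-2}$. Let $\be$ be the unit vector of the $c$-axis, and let $E=\be\be^{\top}$. The constants $C$ now depend only on $d$.

\medskip
\noindent\textbf{Step 1. The model.}
Put $C_*=3^{9^d}2^{d+10}$ and $k=(2C_*)^4$. We use the letters $0$, $*$ and $(i,\pm)$, $1\le i\le k$. Take $K\ge100$ so large that we can assign to the letters $\sa$ numbers $u_\sa\in[-\frac12,\frac12]$ that are $10/K$ apart. Let $s_\sa=(u_\sa,0,\dots,0)$ and
\begin{gather*}
Q_\sa=\{|u-u_\sa|\le3/K,\ |c|\le100,\ |s|\le2\},\\
F_\sa(u,c,s)=\bigl(\pm K(u-u_\sa),\ \gamma_\sa(c),\ s_\sa+s/K\bigr),\\
\gamma_0(c)=\tfrac23c,\qquad\gamma_*(c)=-c,\qquad\gamma_{(i,\pm)}(c)=\tfrac32c\mp\tfrac34 .
\end{gather*}
The sign in front of $K$ is negative only for $\sa=*$.

The convex bodies $Q_\sa$ are disjoint, so are their images, and the maps $F_\sa$ preserve orientation. By the isotopy extension theorem, there is a smooth diffeomorphism $F$ of a large ball $B$ into its interior with $F=F_\sa$ on $Q_\sa$. Fix $\Lambda\ge2\|DF\|_\infty$ and put
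\[
\alpha_0=\bigl(20d(4d+10)\log_2\Lambda\bigr)^{-1}.
\]

Call a matrix \emph{admissible} if it lies within $\delta$ of some $\diag(\pm K,\lambda,K^{-1}I)$ with $\frac23\le|\lambda|\le\frac32$. Here $\delta\le1/100$ is the constant of Lemma \ref{lemma: mat}. We only use cyclic sequences $A_0,\dots,A_{n-1}$ of admissible matrices in which exactly one $\lambda$ is negative. By Lemma \ref{lemma: mat}, their product has a negative central eigenvalue. We write it as $-\exp S$, where $S=S(A_0,\dots,A_{n-1})$.

\begin{lemma}\label{lemma: orbits}
Suppose that $\|g-F\|_{C^1}\le\delta/2$, and let $\Omega$ be the modulus of continuity of $Dg$. For large $n$, the map $g$ has at least $k^{n/4}$ periodic orbits $(p_t)_{t\in\bZ/n}$ with the following properties. Each $p_t$ lies in some $Q_\sa$, at distance at least $1/K$ from its boundary, and $\sa=*$ exactly when $t=0$. All the points of all these orbits are $\Lambda^{-n-1}$ apart. Finally,
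\begin{equation}\label{eq: S}
\bigl|S\bigl(Dg(p_0),\dots,Dg(p_{n-1})\bigr)\bigr|\le3+6\sum_{t=0}^n\Omega(30\cdot0.7^t).
\end{equation}
\end{lemma}

\begin{proof}
By a \emph{curve} we mean the graph over $|u|\le1$ of a $\frac1{10}$-Lipschitz map into $\{|c|\le1,\ |s|\le1\}$. The image of the part of a curve in $Q_\sa$ contains a curve, provided that the bound on $c$ survives. It survives for $\sa=0$, and for $\sa=*$ right after a $0$. It also survives for $\sa=(i,\pm)$ if we choose the sign of $c$ at $u=0$, because $\gamma_{(i,+)}([-0.1,1])=[-0.9,0.75]$.

Given $i_1,\dots,i_n$, we thus find an orbit $y_{-n},\dots,y_n$ with $|u|,|c|,|s|\le1$ and $y_t\in Q_{\sa_t}$. Its letters are $\sa_t=0$ for $t<0$, $\sa_0=*$, and $\sa_t=(i_t,\pm)$ for $t>0$.

For $1\le q\le n$, let $S_q$ be the value of $S$ on the matrices $Dg(y_t)$, $q-n\le t<q$. Passing from $q$ to $q+1$ replaces one matrix of the cyclic sequence, so $|S_{q+1}-S_q|\le3$ by Lemma \ref{lemma: mat}(ii). The same lemma gives $S_{\lceil n/3\rceil}<0<S_n$. Choose $q\ge n/3$ with $|S_q|\le3$.

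We now close up this piece of orbit. Let $g_\sa=F_\sa+(g-F)\circ\pi_\sa$, where $\pi_\sa$ is the nearest point projection onto $Q_\sa$. The system
\[
p_{t+1}=g_{\sa_t}(p_t)\quad(q-n\le t<q),\qquad p_q=p_{q-n},
\]
is a bounded perturbation of an invertible affine system. By Brouwer's theorem it has a solution. The differences $z_t=p_t-y_t$ satisfy $z_{t+1}=\bar A_tz_t$ with admissible matrices $\bar A_t$, and $|z_q-z_{q-n}|\le4$.

Decompose $z_t$ along the splitting of Lemma \ref{lemma: mat}(i). The central components of $z_{q-n}$ and $z_q$ point in opposite directions, so both have length at most $8$. The stable component of $z_{q-n}$ and the unstable component of $z_q$ have length at most $9$. The central direction is contracted for $t<0$ and expanded for $t>0$. Therefore
\[
|z_t|\le30\cdot0.7^{\min(t-q+n,\ q-t)} .
\]
In particular $|c|\le31$ along $(p_t)$. Taking maxima over the cycle in the equations for $u$ and $s$ gives $|u|,|s|\le1$, and then $|u-u_{\sa_t}|\le2/K$. So $(p_t)$ is an orbit of $g$, and (\ref{eq: S}) follows from Lemma \ref{lemma: mat}(ii).

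Take one such orbit for each choice of $i_1,\dots,i_{\lceil n/4\rceil}$. The letter $*$ occurs once per period, so all the resulting points have different itineraries. Within $n$ steps any two of them fall in different sets $Q_\sa$, which are $4/K$ apart. This gives the separation.
\end{proof}

\noindent\textbf{Step 2. The random perturbation.}
For large $n$ put
\begin{gather*}
\ell=\Lambda^{-2n},\qquad\rho=\rho(n)=\Lambda^{-8n},\qquad\kappa=\kappa(n)=\om(\rho),\qquad J=J_\om(n),\\
m=\lfloor J^{1/(4d+10)}\rfloor,\qquad L=m^{4d+5},\qquad r_i=2^{-im^4}\quad(1\le i\le L+1).
\end{gather*}
Note that $r_{L+1}\ge2^{-J}$. The hypothesis on $\om$ gives $\sqrt n\,\kappa(n)\to\infty$ and, for large $n$,
\begin{equation}\label{eq: m}
m\ge\Lambda^{10dn}.
\end{equation}
We use only those $n$ for which $\sqrt n\,\kappa(n)\ge\max(1,\sqrt t\,\kappa(t))$ for all integers $1\le t\le n$. There are infinitely many. For such $n$ we have $\om(\Lambda^{-8t})\le\kappa\sqrt{2n/t}$ for all real $t\in(0,n]$. Hence
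\begin{equation}\label{eq: peak}
\om(\ell)\le3\kappa,\qquad\sum_{t=0}^n\om(30\cdot0.7^t)\le Cn\kappa .
\end{equation}

Let $\xi_n$ be a sum of independent terms, one for each $z\in\ell\bZ^d$. A term is of one of three types, each with probability $1/3$. The first type is zero. The other two have the form
\[
\chi\bigl((x-z)/\ell\bigr)\bigl(a+\phi(c)\be\bigr),
\]
where $a$ is uniform in $[-\rho,\rho]^d$ and, respectively,
\[
\phi(c)=\kappa\rho\sin(c/\rho+2\pi\theta)\qquad\text{or}\qquad\phi(c)=2^{-n}r_i\,\psi(c/r_i+\theta).
\]
Here $\psi$ is the function of Lemma \ref{lemma: walk}. The phase $\theta$ is uniform in $[0,1]$, the index $i$ is uniform in $\{1,\dots,L\}$, and all choices are independent.

The map $\xi_n$ is smooth, with a deterministic bound on its $C^2$ norm, and $\|\xi_n\|_{C^1}\le C\kappa$. Applying (\ref{eq: bump}) with $r=\rho$ and with $r=2^{-J}$, we also get $[D\xi_n]_\om\le C$.

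Let $\ve_0>0$ be a small constant. Choose $n_1<n_2<\cdots$ so sparse that, for all $j$ and all outcomes,
\begin{gather*}
\sum_l\|\xi_{n_l}\|_{C^1}\le\ve_0,\qquad\sum_{l>j}\|\xi_{n_l}\|_{C^1}\le\ve_0\kappa(n_j),\\
1+\|D^2F\|_\infty+\sum_{l<j}\|D^2\xi_{n_l}\|_\infty\le\ve_0\sqrt{n_j} .
\end{gather*}
Put $f_*=F+\sum_j\xi_{n_j}$. To see that $f_*\in C^{1,\om}$, consider an increment of $Df_*$ over a distance $t\in(\rho(n_{j+1}),\rho(n_j)]$. The map $F$ and the terms with $l<j$ contribute at most $\sqrt{n_j}\,t\le\om(t)$. The $j$-th term contributes at most $C\om(t)$, and the later terms at most $C\kappa(n_{j+1})\le C\om(t)$. For small $\ve_0$ and $\|h\|_\om\le\ve_0$, the map $f=f_*+h$ lies in $\eD_\om$ and is $\Lambda$-Lipschitz.

Fix such an $h$ and a large $n=n_j$. Condition on all $\xi_{n_l}$ with $l\ne j$, so that $g=f-\xi_n$ is fixed. The modulus of continuity of $Dg$ satisfies $\Omega(r)\le\ve_0(\sqrt n\,r+\om(r)+2\kappa)$. By (\ref{eq: S}) and (\ref{eq: peak}), the orbits of Lemma \ref{lemma: orbits} satisfy
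\begin{equation}\label{eq: small}
|S|\le C\ve_0n\kappa,\qquad\text{and moreover}\qquad\Omega(\ell)\le C\ve_0\kappa .
\end{equation}

For each of these orbits we shall find an event of probability at least $C_*^{-n}$ on which $P_{2n}(f)\ge m/50$. The event will depend only on the terms of $\xi_n$ whose supports meet the balls $B(p_t,\ell)$. The events of different orbits are then independent, because the orbits are separated. The probability that all of them fail is at most
\[
\exp(-k^{n/4}C_*^{-n})=\exp(-2^n).
\]
The Borel--Cantelli lemma then yields (\ref{eq: low}).

\medskip
\noindent\textbf{Step 3. A change of variables.}
Fix one of the orbits. At most $9^d$ terms of $\xi_n$ meet each ball $B(p_t,\ell)$. We require that the term at the grid point nearest to $p_t$ be of the third type for $t=0$, and of the second type for $t\ne0$. We require that all other terms meeting these balls vanish. This has probability at least $3^{-9^dn}$, and we condition on it. Then
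\[
f=g+a_t+\phi_t(c)\be\qquad\text{on }B(p_t,\ell).
\]

On the convex set $\prod_tB(p_t,\ell/2)$ define
\[
\Gamma_\phi(\bx)=\bigl(x_{t+1}-g(x_t)-\phi_t(c_t)\be\bigr)_{t\in\bZ/n},
\]
where $c_t$ is the $c$-coordinate of $x_t$. Thus $\bx$ is a periodic orbit of $f$ exactly when $\Gamma_\phi(\bx)=(a_t)$.

If $\Gamma_\phi(\bx)-\Gamma_\phi(\bx')=(w_t)$, then $z_t=x_t-x_t'$ solves $z_{t+1}=\bar A_tz_t+w_t$ with admissible $\bar A_t$. By Lemma \ref{lemma: mat}(iii), $\max|z_t|\le\Lambda^{3n}\max|w_t|$. So $\Gamma_\phi$ is injective. Its Jacobian has the form $\pm\det(I-A_{n-1}\cdots A_0)$, and its modulus lies between $(K/4)^n$ and $(4K)^n$.

The same facts hold for $\phi=0$. The open map $\Gamma_0$ vanishes at $(p_t)$ and sends the boundary of its domain outside the cube $[-\rho/2,\rho/2]^{dn}$. Hence its image contains this cube, and the preimage $X$ of the cube satisfies
\[
\vol X\ge\rho^{dn}(4K)^{-n}.
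\]
Since $|\phi_t|\le\rho/2$, we have $\Gamma_\phi(X)\subset[-\rho,\rho]^{dn}$ for every $\phi$.

Below we declare certain pairs $(\bx,\phi)$ with $\bx\in X$ to be \emph{good}. Our event is that $(a_t)=\Gamma_\phi(\bx)$ for some good pair. By the change of variables formula, its conditional probability is at least
\begin{equation}\label{eq: KRlow}
(2\rho)^{-dn}(K/4)^n\int_X\bP_\phi\bigl((\bx,\phi)\text{ is good}\bigr)\,d\bx .
\end{equation}
The advantage of this formula is that the orbit $\bx$ stays fixed while $\phi$ varies.

\medskip
\noindent\textbf{Step 4. Good pairs.}
A pair is good if it meets the three conditions below.

Extend $g$ to a compactly supported Lipschitz map of $\bR^d$, and apply Lemma \ref{lemma: flat} with $\ve=m^{-2}$. The average volume of the sets $\eB_i$ is at most $C/m$. Our \emph{first condition} is that no $x_t$ lies in $\eB_i$, where $i$ is the index used by $\phi_0$.

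For each $t$, the point $x_t$ and the $n-1$ components of $\Gamma_0(\bx)$ with index different from $t-1$ form a volume preserving system of coordinates. So the volume of the part of $X$ where the first condition fails, averaged over $i$, is at most $Cn\rho^{d(n-1)}/m$. By (\ref{eq: m}) this is at most $\frac12\vol X$.

Fix $\bx$ and $i$ that satisfy the first condition, and let $\hat A_t=M_i(x_t)$ be the matrices of Lemma \ref{lemma: flat}. That lemma implies $\|\hat A_t-Dg(p_t)\|\le\Omega(\ell)+Cm^{-2}$. For $w\in[-1,1]$ and $\beta\in[-1,1]^{n-1}$ put
\[
S(w,\beta)=S\bigl(\hat A_0+2^{-n}wE,\ \hat A_1+\kappa\beta_1E,\ \dots,\ \hat A_{n-1}+\kappa\beta_{n-1}E\bigr).
\]
If $\ve_0$ is small, then (\ref{eq: small}) and Lemma \ref{lemma: mat}(ii) give
\[
|S(0,0)|\le n\kappa/10,\qquad\kappa/3\le\partial_{\beta_t}S\le3\kappa,\qquad\partial_wS\le-2^{-n}/3 .
\]
The actual slopes are $\phi_t'(c_t)=\kappa\beta_t$ with $\beta_t=\cos(c_t/\rho+2\pi\theta_t)$. These $\beta_t$ are independent and have density at least $1/\pi$ on $[-1,1]$. Our \emph{second condition} is that $|S(0,\beta)|\le2^{-n}/6$.

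To estimate its probability, note that $S(0,-b)<0<S(0,b)$ for every $b\in[\frac12,1]^{n-1}$. So for some $t$, the function $S(0,\cdot)$ vanishes on the segment
\[
(b_1,\dots,b_{t-1},y,-b_{t+1},\dots,-b_{n-1}),\qquad|y|\le1 .
\]
On this segment the second condition holds in an interval of length at least $2^{-n}/18$. One value of $t$ serves at least a fraction $1/n$ of the vectors $b$. By Fubini's theorem, the second condition has probability at least $(4\pi)^{-n}/(18n)$.

When it holds, there is $w_*\in[-\frac12,\frac12]$ with $S(w_*,\beta)=0$. This number does not depend on $\theta_0$. Our \emph{third condition} is that $c_0/r_i+\theta_0$ has the property in Lemma \ref{lemma: walk} for this $w_*$. Its conditional probability is at least $1/3$.

For large $n$, the integral in (\ref{eq: KRlow}) is therefore at least $20^{-n}\vol X$. So our event has probability at least
\[
3^{-9^dn}\,2^{-dn}\,16^{-n}\,20^{-n}\ge C_*^{-n}.
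\]

\medskip
\noindent\textbf{Step 5. Counting periodic points.}
Suppose that $(\bx,\phi)$ is good and that $\bx$ is an orbit of $f$. Let $R_l$ and $w_l$ be given by Lemma \ref{lemma: walk}. Fix $l$ and put $R=r_iR_l$, so that $m^2r_{i+1}\le R\le m^{-2}r_i$. Let $A_0,\dots,A_{n-1}$ be the matrices that define $S(w_l,\beta)$, and let $A$ be their product.

Lemmas \ref{lemma: flat} and \ref{lemma: walk}, together with Taylor's formula for the sine, give
\[
|f(x_t+y)-x_{t+1}-A_ty|\le Cm^{-2}R,\qquad|y|\le R .
\]
On the sphere $|y|=\Lambda^{-2n}R$ we can iterate this $2n$ times, and we find
\[
|f^{2n}(x_0+y)-x_0-A^2y|\le Cn\Lambda^{4n}m^{-2}|y| .
\]
On the other hand $|S(w_l,\beta)|\ge2^{-n}/(3m)$, so Lemma \ref{lemma: mat}(iii) gives
\[
|(I-A^2)y|\ge2^{-n}|y|/(Cm).
\]
By (\ref{eq: m}), the second bound exceeds the first. Hence $\mathrm{id}-f^{2n}$ has no zero on this sphere about $x_0$. Its degree on the enclosed ball is the sign of $\det(I-A^2)$, which is the sign of $S(w_l,\beta)$.

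This sign alternates with $l$. So there is a fixed point of $f^{2n}$ between any two consecutive spheres, and $P_{2n}(f)\ge m/50$. This completes the proof of (\ref{eq: low}).

\medskip
Finally, let $\nu$ be any compactly supported probability measure on $C^{1,\om}$. Some ball of radius $\ve_0$, with center $h_0$ say, has positive measure. By Fubini's theorem there is a value of $f_*$ such that $f_*-h_0+h$ satisfies (\ref{eq: low}) for $\nu$-almost every $h$ in this ball. Thus $\nu$ charges a translate of the set in the theorem, and this set is not shy. \qed

\subsection{Proof of Corollaries \ref{cor: thr} and \ref{cor: rate}}\label{s: cor}
If $\alpha(\om)>0$, then Theorem \ref{th: up} applies. If $\alpha(\om)<\alpha_0$, then Theorem \ref{th: low} applies, and $n^{-1}\log_2J_\om(n)\to1/\alpha(\om)$. In that case (\ref{eq: low}) implies
\[
\boldsymbol p(f)\ge\frac{\log2}{(8d+22)\,\alpha(\om)},
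\]
where the right side is infinite if $\alpha(\om)=0$. This proves Corollary \ref{cor: thr}.

For Corollary \ref{cor: rate}, recall that a $\Lambda$-Lipschitz map of $B$ has entropy at most $d\log\Lambda$, and that a union of two shy sets is shy \cite{HSY}. So the set of Theorem \ref{th: low} remains non-shy after we remove the shy set $\{\boldsymbol p=\infty\}$. \qed

\appendix

\section{Products of almost diagonal matrices}\label{s: mat}

Fix $K\ge100$. Let $A_t$, $t\in\bZ/n$, be matrices within $\delta$ of $\diag(\pm K,\lambda_t,K^{-1}I)$, where $\frac23\le|\lambda_t|\le\frac32$ and exactly one $\lambda_t$ is negative. For a given pattern of signs, such sequences form a convex set. Put $A=A_{n-1}\cdots A_0$.

\begin{lemma}\label{lemma: mat}
If $\delta=\delta(d,K)$ is small and $n$ is large, then the following hold.

\emph{(i)} There are splittings $\bR^d=V_t^u\oplus V_t^c\oplus V_t^s$, $t\in\bZ/n$, of dimensions $1,1,d-2$, such that $A_tV_t^\bullet=V_{t+1}^\bullet$. The associated projections have norm at most $2$. On the three summands, $A_t$ multiplies lengths by factors within one percent of $K$, $|\lambda_t|$ and $K^{-1}$, respectively.

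\emph{(ii)} The eigenvalue of $A$ on $V^c_0$ is $-\exp S$, where $S$ is a smooth, cyclically invariant function of the $A_t$. It satisfies
\[
\Bigl|S-\sum_t\log|\lambda_t|\Bigr|\le\frac n{50},\qquad|\partial_{A_t}S[H]|\le3\|H\|,\qquad\operatorname{sign}(\lambda_t)\,\partial_{A_t}S[E]\ge\frac13 .
\]

\emph{(iii)} We have $\|(I-A)^{-1}\|\le C$ and $(K/4)^n\le|\det(I-A)|\le(4K)^n$. If $S\ne0$, then $\|(I-A^2)^{-1}\|\le C/\min(1,|S|)$, and $\det(I-A^2)$ has the sign of $S$.
\end{lemma}

\begin{proof}
For $\delta=0$ the coordinate splitting is dominated, uniformly in the sequence. Take arbitrarily narrow cones about the $u$-axis and the $(u,c)$-plane. For small $\delta$ they are mapped strictly into themselves by each $A_t$. Likewise, narrow cones about the $s$-space and the $(c,s)$-space are mapped strictly into themselves by each $A_t^{-1}$. By the cone criterion for dominated splittings \cite[Appendix B]{BDV}, there are invariant splittings that converge uniformly to the coordinate splitting as $\delta\to0$. This gives (i).

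Let $v_t\in V_t^c$ have $c$-coordinate $1$. Let $v_t^*$ be the linear form that vanishes on $V_t^u\oplus V_t^s$ and equals $1$ on $v_t$. Then $A_tv_t=\hat\lambda_tv_{t+1}$, and $\prod\hat\lambda_t$ is a simple negative eigenvalue of $A$. The formula for the derivative of a simple eigenvalue gives
\[
\partial_{A_t}S[H]=v^*_{t+1}(Hv_t)/\hat\lambda_t .
\]
As $\delta\to0$ we have $v_t\to\be$, $v_t^*\to\be^\top$ and $\hat\lambda_t-\lambda_t\to0$ uniformly. This gives (ii).

For (iii), treat the three summands of $V_0^u\oplus V_0^c\oplus V_0^s$ separately. The central factors of $I-A$ and $I-A^2$ are $1+\exp S$ and $1-\exp2S$. The unstable factor of $\det(I-A^2)$ is negative and the stable one is positive.
\end{proof}

\section{Slopes of Lipschitz functions at small scales}\label{s: slopes}

The first lemma says that a given Lipschitz map, at most points, has an almost constant slope throughout most ranges of scales.

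\begin{lemma}\label{lemma: flat}
Let $G:\bR^d\to\bR^d$ be Lipschitz with compact support. Let $r_1>\dots>r_{L+1}>0$ and $0<\ve<1$. There are open sets $\eB_i$ with $\sum_{i\le L}\vol\eB_i\le C\ve^{-2d-2}$, and continuous matrix valued functions $M_i$, such that
\[
|G(x+y)-G(x)-M_i(x)y|\le C\ve R
\]
whenever $x\notin\eB_i$, $r_{i+1}/\ve\le R\le\ve r_i$ and $|y|\le R$. The constant $C$ depends only on $d$, the Lipschitz constant, and the volume of the support.
\end{lemma}

\begin{proof}
Let $G_i$ be the convolution of $G$ with the Gaussian density of covariance $r_i^2I$. Put $H_i=G_{i+1}-G_i$ and $M_i=DG_i$. The Fourier multipliers that send $G$ to the $H_i$ are nonnegative and have sum at most $1$. So $\sum_i\|DH_i\|_2^2\le\|DG\|_2^2$.

Let $\eB_i$ be the set where the Hardy--Littlewood maximal function of $|DH_i|$ exceeds $\ve^{d+1}$. The bound on the volumes follows from the maximal inequality in $L^2$.

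Let $x\notin\eB_i$. Since $DH_i$ is bounded, the mean of $|DH_i|^{d+1}$ on $B(x,R)$ is at most $C\ve^{d+1}$. By Morrey's inequality, $H_i$ oscillates by at most $C\ve R$ on this ball. It remains to note that $|G-G_{i+1}|\le Cr_{i+1}$ and $\|D^2G_i\|_\infty\le C/r_i$.
\end{proof}

The second lemma builds a function whose slope, inside one prescribed range of scales, crosses any given level many times.

\begin{lemma}\label{lemma: walk}
For every large integer $m$ there is a smooth $1$-periodic function $\psi$ with $|\psi|\le1$, $|\psi'|\le1$ and $|\psi''|\le2^{m^4}$, such that for each $w_*\in[-\frac12,\frac12]$ the following holds for a set of $\theta\in[0,1]$ of measure at least $1/3$. There are radii
\[
m^{-2}\ge R_0>R_1>\dots>R_N\ge m^22^{-m^4},\qquad N\ge m/50,
\]
and slopes $w_l\in[-1,1]$ with $(-1)^l(w_l-w_*)\ge1/m$, such that
\[
|\psi(\theta+y)-\psi(\theta)-w_ly|\le m^{-2}R_l,\qquad|y|\le R_l .
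\]
\end{lemma}

\begin{proof}
Let $b=2m^8$ and $T=m^3$. Let $W_j(\theta)$ be the walk that starts at $0$, takes a $j$-th step $\pm1/m$ according to the parity of the $j$-th digit of $\theta$ in base $b$, and is stopped at $\pm1$. Under Lebesgue measure this is a stopped simple random walk. Let $\psi$ be the periodic function $\theta\mapsto\int_0^\theta W_T$, mollified at scale $b^{-T-1}$. It obeys the stated bounds.

Let $j\le T$, and suppose that $\theta$ is at distance more than $m^{-4}b^{-j}$ from $b^{-j}\bZ$. On the $b$-adic interval of length $b^{-j}$ that contains $\theta$, the function $W_j$ is constant. The function $W_T-W_j$ has integral zero over any two adjacent $b$-adic subintervals of length $b^{-j-1}$. Hence, for $|y|\le m^{-4}b^{-j}$,
\[
|\psi(\theta+y)-\psi(\theta)-W_j(\theta)y|\le10\,b^{-j-1}\le m^{-2}\cdot m^{-4}b^{-j}.
\]
Outside a set of measure $4/m$, this holds for all $j\le T$.

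Choose $w_\pm\in m^{-1}\bZ$ with $\pm(w_\pm-w_*)\ge1/m$ and $w_+-w_-=3/m$. By the gambler's ruin formula, the walk reaches $w_+$ before it stops with probability at least $0.6$. Each later passage from $w_\pm$ to $w_\mp$ fails with probability at most $8/m$. So $\lceil m/50\rceil$ successive passages occur with conditional probability at least $0.8$. The mean stopping time is $m^2$, so the walk stops by time $T$ with probability at least $1-1/m$.

All these events occur together with probability at least $0.48-5/m\ge1/3$. If $j_l$ are the times of the successive visits to $w_+,w_-,w_+,\dots$, we take $R_l=m^{-4}b^{-j_l}$ and $w_l=W_{j_l}(\theta)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCDW} F. Abdenur, C. Bonatti, S. Crovisier, L. J. D\'iaz, L. Wen: \emph{Periodic points and homoclinic classes}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1--22.

\bibitem{Ar} V. I. Arnold: \emph{Arnold's Problems}, Springer and PHASIS, 2004.

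\bibitem{AM} M. Artin, B. Mazur: \emph{On periodic points}, Ann. of Math. \textbf{81} (1965), 82--99.

\bibitem{AST} M. Asaoka, K. Shinohara, D. Turaev: \emph{Fast growth of the number of periodic points arising from heterodimensional connections}, arXiv:1808.07218.

\bibitem{AW} J.-M. Aza\"is, M. Wschebor: \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem{Be} P. Berger: \emph{Generic family displaying robustly a fast growth of the number of periodic points}, Acta Math. \textbf{227} (2021); arXiv:1701.02393.

\bibitem{BD} C. Bonatti, L. J. D\'iaz: \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996), 357--396.

\bibitem{BDF} C. Bonatti, L. J. D\'iaz, T. Fisher: \emph{Super-exponential growth of the number of periodic orbits inside homoclinic classes}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 589--604.

\bibitem{BDV} C. Bonatti, L. J. D\'iaz, M. Viana: \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.

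\bibitem{CMY} S.-N. Chow, J. Mallet-Paret, J. A. Yorke: \emph{A periodic orbit index which is a bifurcation invariant}, in Geometric Dynamics, Lecture Notes in Math. \textbf{1007}, Springer, 1983, 109--131.

\bibitem{Do} J. R. Dorronsoro: \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985), 21--31.

\bibitem{Fr} J. Franks: \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{158} (1971), 301--308.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke: \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{Ka} V. Yu. Kaloshin: \emph{Generic diffeomorphisms with superexponential growth of number of periodic orbits}, Comm. Math. Phys. \textbf{211} (2000), 253--271; arXiv:math/9902159.

\bibitem{KH0} V. Yu. Kaloshin, B. R. Hunt: \emph{A stretched exponential bound on the rate of growth of the number of periodic points for prevalent diffeomorphisms I}, Electron. Res. Announc. Amer. Math. Soc. \textbf{7} (2001), 17--27.

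\bibitem{KH} V. Yu. Kaloshin, B. R. Hunt: \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007), 89--170.

\bibitem{SS} M. Shub, D. Sullivan: \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology \textbf{13} (1974), 189--191.

\bibitem{Typ} \emph{Typicality of $C^\infty$-maps displaying a fast growth of the number of periodic points}, preprint, arXiv:2612.43783.

\end{thebibliography}

\end{document}
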